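# Sums of adjoint orbits in a reductive Lie algebra

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group over $\mathbf C$ with Lie algebra $\mathfrak g$, and let $O_1,\dots,O_m$ ($m\ge2$) be adjoint orbits. A *solution* is a tuple $(x_1,\dots,x_m)\in\mathfrak g^m$ with sum $0$. It is *irreducible* if no proper parabolic subalgebra contains all the $x_i$.

The additive Deligne–Simpson problem asks when $\prod O_i$ contains an irreducible solution. Its closed form asks when $\prod\bar O_i$ contains a solution; for semisimple orbits this just asks whether $0\in O_1+\dots+O_m$. For generic eigenvalues the two questions coincide (see 5.1).

For $GL_n$ the problem was formulated by Kostov (see [Ko04]), following Simpson's work [Si91] on products of matrices. Crawley-Boevey [CB03] solved it by means of quivers; for the multiplicative problem see [CH25], [Sh25]. For general $G$ there is no quiver, and the problem is among the further directions listed in [He26]. The closest results for general $G$ known to us concern a variant with two singular points, one of them irregular [JY23], [KW26]. Springer representations enter the criterion of [JY23].

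In this paper we solve the closed form for all $G$ and all orbits (Theorem 1.5). Hence we also solve the additive Deligne–Simpson problem for all $G$ and all generic tuples (Corollary 5.2). We do not decide irreducibility for non-generic tuples, and for the multiplicative problem we obtain only 5.3.

The answer rests on the invariant which defines the Strata in [L15], [L20]. To an element $x$ one attaches the Springer representation of its nilpotent part in the centralizer of its semisimple part, and then applies $j$-induction. The result $E_x$ is a definite space of polynomials on a Cartan subalgebra, so the spaces $E_{x_1},\dots,E_{x_m}$ can be *multiplied*. We show that solutions exist exactly when this product, formed in $G$ or in a reductive subgroup of maximal rank, is not contained in an explicit ideal generated by products of roots.

**0.2.** Several tools are borrowed.

- The ideal in 1.3 is that of Dahmen and Micchelli [DM85]. Proposition 2.2 is a form of their duality theorem (compare [HS02]); we include a proof.
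- The cycles $\sigma_w$ in 2.4 are the specializations used in [CG97]; they are also stable envelopes [MO19].
- Inducing Lagrangian cycles from a parabolic subgroup imitates [L91].
- The minimization in 4.5 is modelled on [Ke78] and [Si10].

**0.3.** *Notation.* We fix a maximal torus $T$ in a Borel subgroup $B=TU$, with Lie algebras $\mathfrak t$ and $\mathfrak b=\mathfrak t\oplus\mathfrak n$. Let $W$ be the Weyl group, $R\supset R^+$ the roots and positive roots, $N=|R^+|$, and $\mathcal B=G/B$.

We fix an invariant symmetric form $(\,,)$ on $\mathfrak g$ which is rational and positive definite on $\mathfrak t_{\mathbf Q}$. It identifies $\mathfrak g$ and $\mathfrak t_{\mathbf Q}$ with their duals. Let $S=\oplus_jS^j$ be the ring of polynomial functions on $\mathfrak t_{\mathbf Q}$. Cohomology and Chow groups have coefficients in $\mathbf Q$. We identify $S$ with $H^*_G(\mathcal B)$ so that $f$ restricts to $w(f)$ at the $T$-fixed point $wB$.

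For a rational cocharacter $\lambda$ of $G$, let $\mathfrak g_c(\lambda)$ be the weight spaces and $\mathfrak g_{\ge c}(\lambda)=\oplus_{c'\ge c}\mathfrak g_{c'}(\lambda)$. Let $P(\lambda)$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}(\lambda)$.

## Contents

1. Admissible tuples.
2. Toric cycles.
3. Examples.
4. Proof of Theorem 1.5.
5. Further results.

## 1. Admissible tuples

**1.1.** Let $L\supset T$ be a Levi subgroup, with Lie algebra $\mathfrak l$, Weyl group $W_L$ and $N_L$ positive roots. Let $e\in\mathfrak l$ be nilpotent, with $L$-orbit $O'$. The variety $\mathcal B^L_e$ of Borel subalgebras of $\mathfrak l$ containing $e$ has pure dimension $b=N_L-\frac12\dim O'$, see [Sp82]. We use the following known facts.

(a) *The Springer representation of $W_L$ attached to $e$ and the trivial local system occurs once in $S^b$ and does not occur in lower degrees. Denote this copy by $E'$. The restriction map $S^b\to H^{2b}(\mathcal B^L_e)$ is injective on $E'$ and vanishes on the $W_L$-stable complement of $E'$; see* [BM81], [Ho84].

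(b) *The irreducible components of $O'\cap\mathfrak n$ have codimension $b$ in $\mathfrak l\cap\mathfrak n$. The $T$-equivariant classes of their closures span $E'$; see* [J84], [Ho84].

The $b$-th power of an ample class has positive degree on the fundamental cycle of $\mathcal B_e^L$. Hence (a) implies:

(c) *there exists $p\in E'$ with $\int_{\mathcal B_e^L}p\ne0$.*

**1.2.** Let $x\in\mathfrak g$ have orbit $O$. After conjugation its Jordan decomposition is $x=a+e$ with $a\in\mathfrak t$. We apply 1.1 to $L=Z_G(a)$ and $e$, and set
$$b_x=b,\qquad E_x=\sum_{w\in W}w(E')\subset S^{b}.$$
Thus $E_x=j_{W_L}^W(E')$ in the sense of [LS79]. It depends only on $O$. It is the representation attached in [L15], [L20] to $\exp(\epsilon x)$ for small $\epsilon\neq0$. We show:

(a) *$E_x$ is spanned by the $T$-equivariant classes $[V]\in H_T^{2b}(a'+\mathfrak n)=S^b$ of certain closed $B$-stable subvarieties $V\subset\bar O\cap(a'+\mathfrak n)$, with $a'\in Wa$.*

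The action of $U$ gives an isomorphism $U\times^{U\cap L}(a+\mathfrak l\cap\mathfrak n)\to a+\mathfrak n$. Let $V'$ be the closure of a component of $O'\cap\mathfrak n$. Then $V=U\cdot(a+V')$ is closed, $B$-stable and contained in $\bar O$, and $[V]=[V']$. By 1.1(b) these classes span $E'$. Conjugating $x$ by a representative of $w\in W$, we obtain $w(E')$ in the same way. This proves (a).

**1.3.** For a Levi subgroup $M\supset T$ with root system $R_M$, let $\Delta_M$ be the product of the roots in $R^+-R_M$. Define the ideal
$$J_G=\big(\Delta_M^{\,m-2};\ M\ne G\big)\subset S,$$
where $M$ runs over all proper Levi subgroups containing $T$. If $G=T$, then $J_G=0$.

We say that $(x_1,\dots,x_m)\in\mathfrak g^m$ is *admissible for $G$* if

(a) $x_1+\dots+x_m\in[\mathfrak g,\mathfrak g]$, and

(b) $p_1p_2\cdots p_m\notin J_G$ for some $p_1\in E_{x_1},\dots,p_m\in E_{x_m}$.

Condition (a) involves only the central components of the $x_i$. Condition (b) involves only the spaces $E_{x_i}$, and it is unchanged on passing to the adjoint group.

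**1.4.** The connected reductive subgroups $H$ with $T\subset H\subset G$ correspond to the closed symmetric subsets of $R$. The definitions in 1.2 and 1.3 apply to $H$, with the same ring $S$. For any orbit $O$, the set $\bar O\cap\mathfrak h$ is a finite union of $H$-orbits. Hence condition (ii) below is a finite problem of linear algebra in $S$.

**Theorem 1.5.** *For any adjoint orbits $O_1,\dots,O_m$ in $\mathfrak g$, the following are equivalent.*

(i) $0\in\bar O_1+\dots+\bar O_m$.

(ii) *There exist a connected reductive subgroup $H$ with $T\subset H\subset G$, and elements $x_i\in\bar O_i\cap\mathfrak h$, such that $(x_1,\dots,x_m)$ is admissible for $H$.*

We prove this in §4, using the cycles constructed in §2.

## 2. Toric cycles

**2.1.** Let $D$ be a torus and let $S_D=H_D^*(\mathrm{point})$. Let $X$ be a finite list of characters of $D$ contained in an open half space. A sublist is *thin* if it does not span the space of rational characters. Let $J(X)\subset S_D$ be the ideal generated by the products $\prod_{\alpha\in X-X'}\alpha$ with $X'$ thin.

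A rational character $\eta$ is *generic* if it lies in the span of no thin sublist. Let $\mathbf C^X$ be the representation with weights $X$. Let $\mathbf C^X_\eta$ be the set of vectors $v$ such that $\eta$ lies in the cone generated by the weights of the nonzero coordinates of $v$.

For generic $\eta$, the quotient $Y_\eta(X)=[\mathbf C^X_\eta/D]$ is a projective toric orbifold, possibly empty. It is unchanged by small perturbations of $\eta$. Its cohomology is a quotient of $S_D$ and satisfies Poincaré duality.

**Proposition 2.2.** *A homogeneous $f\in S_D$ lies in $J(X)$ if and only if $\int_{Y_\eta(X)}f\psi=0$ for all generic $\eta$ and all $\psi\in S_D$.*

If $X'$ is thin, the corresponding generator of $J(X)$ is the class of the subspace $\mathbf C^{X'}$, which misses $\mathbf C^X_\eta$. This proves one implication.

Assume now that $f\notin J(X)$. We find $\eta,\psi$ by induction on $|X|$. If $X$ is empty, then $D$ must be trivial and the result is clear. Otherwise choose $\alpha\in X$ on an extremal ray of the cone generated by $X$. Let $D'=(\ker\alpha)^0$, and let $\bar X$ be the list of nontrivial restrictions to $D'$ of the members of $X$. It lies in an open half space. Let $\bar f$ be the restriction of $f$.

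Suppose that $\bar f\notin J(\bar X)$. By induction, $\bar f$ is nonzero on some $Y_{\bar\eta}(\bar X)$. Lift $\bar\eta$ to $D$, add a large multiple of $\alpha$, and perturb the result to a generic $\eta$. Setting the coordinate $\alpha$ equal to $1$ and the other coordinates proportional to $\alpha$ equal to $0$ gives a $D'$-equivariant map $\mathbf C^{\bar X}_{\bar\eta}\to\mathbf C^X_\eta$. Hence $f$ is nonzero on $Y_\eta(X)$, and Poincaré duality provides $\psi$.

Suppose that $\bar f\in J(\bar X)$. The generators of $J(\bar X)$ lift to $J(X)$, so $f\equiv\alpha f'$ modulo $J(X)$ with $f'$ homogeneous. Since $\alpha J(X-\{\alpha\})\subset J(X)$, we have $f'\notin J(X-\{\alpha\})$. By induction, $\int_{Y_\eta(X-\{\alpha\})}f'\psi\ne0$ for some $\psi$ and some $\eta$, which we can take generic for $X$. This integral equals $\int_{Y_\eta(X)}\alpha f'\psi=\int_{Y_\eta(X)}f\psi$. The induction is complete.

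**2.3.** In the rest of this section $G$ is semisimple. We write $Y_\eta$ for $Y_\eta(X)$, where $X$ is the list of weights of $T$ on $\mathfrak n^{m-2}$. For this list we have $J(X)=J_G$.

Let $P_1,\dots,P_m$ be parabolic subgroups containing $B$. Let $\theta_i\in\mathfrak t_{\mathbf Q}$ be a dominant weight defining an ample class on $G/P_i$. Consider a closed $G$-stable subvariety of $\mathbf C\times\prod_i(\mathfrak g\times G/P_i)$, where $G$ acts trivially on $\mathbf C$, and a point $z=(s,(x_i,y_i)_i)$ of it. For dominant $\lambda\in\mathfrak t_{\mathbf Q}$ and $y_i\in Bw_iP_i/P_i$, set
$$\mathrm{wt}(z,\lambda)=-\sum_i(\lambda,w_i\theta_i).$$
This extends by $G$-invariance to all rational cocharacters. It is the Hilbert–Mumford weight of $(y_i)$. The following facts are standard; for (a) see [GHH15].

(a) *The point $z$ is semistable (resp. stable) if and only if $\mathrm{wt}(z,\lambda)\ge0$ (resp. $>0$) for every $\lambda\ne0$ such that all $x_i$ lie in $\mathfrak g_{\ge0}(\lambda)$. The semistable locus has a good quotient, which is projective over $\mathbf C\times\mathfrak g^m/\!/G$.*

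(b) *The function $\mathrm{wt}(\cdot,\lambda)$ is constant on a product of $P(\lambda)$-orbits in $\prod G/P_i$, and is strictly smaller on the boundary of that product.*

Now take all $P_i=B$. For $w=(w_i)\in W^m$ put $\eta_w=-\sum w_i\theta_i$. We call $\theta$ *generic* if no $\eta_w$ lies in a proper subspace spanned by roots. In this case semistable points are stable. Indeed, the dominant $\lambda$ occurring in (a) form a face of the dominant chamber, and the weight is nonzero on each edge of this face.

**2.4.** We fix a generic $\theta$ and use the superscript $st$ for stable loci. Let $\tilde{\mathfrak g}=G\times^B\mathfrak b\subset\mathfrak g\times\mathcal B$, with its usual map to $\mathfrak t$. Let
$$Z=\{(x_i,y_i)_i\in\tilde{\mathfrak g}^m;\ \textstyle\sum x_i=0\},$$
and let $Z_a$ be the fibre of $Z$ over $a\in\mathfrak t^m$.

Let $\Lambda=\{(x,y)\in\tilde{\mathfrak g};\ x\in\mathfrak n\}$. Its irreducible components are the closures of the conormal bundles of the Schubert cells. They are $B$-stable of dimension $N$. Let $\mathcal C$ be the $\mathbf Q$-vector space with these components as basis.

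Choose regular elements $h_1,\dots,h_m\in\mathfrak t$ with sum $0$. For $v\in W$, let $\Sigma_{i,v}$ be the closure in $\mathbf C\times\tilde{\mathfrak g}$ of
$$\{(s,x,y);\ y\in BvB/B,\ x\in sh_i+\mathfrak n\}.$$
The displayed set is a bundle of affine spaces over $\mathbf C\times BvB/B$, of total dimension $N+1$.

The fibre of $\Sigma_{i,v}$ at $s=1$ is $\{(\mathrm{Ad}(u)h_i,uvB);\ u\in U\}$. Its fibre at $s=0$ defines a cycle $\sigma_{i,v}\in\mathcal C$. This cycle is the component attached to $v$, plus a combination of components attached to elements smaller than $v$ in the Bruhat order. Hence

(a) *for each $i$, the cycles $\sigma_{i,v}$ ($v\in W$) form a basis of $\mathcal C$.*

Let $\mathcal N\subset\mathbf C\times Z$ be the $G$-saturation of the set defined by $x_i\in sh_i+\mathfrak n$ for all $i$. It is closed. On $\mathcal N$, the image of $(x_i)$ in $\mathfrak g^m/\!/G$ is that of $(sh_i)$. By 2.3(a), $\mathcal N^{st}/G$ is therefore projective over $\mathbf C$.

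We use equivariant Chow groups [EG98] and refined Gysin maps [F84]. Given $c_1,\dots,c_m\in\mathcal C$, perform the following operations.

1. Apply to $c_1\times\dots\times c_m$ the refined Gysin map of $\{0\}\subset\mathfrak n$, with respect to the sum map $\Lambda^m\to\mathfrak n$.
2. Induce from $B$ to $G$.
3. Push forward along the proper action map to the fibre $\mathcal N_0\subset Z_0$.
4. Restrict to $\mathcal N_0^{st}$.

The result is a class of dimension $d=mN-\dim G$ on the proper stack $[\mathcal N_0^{st}/G]$.

An element $\phi=f_1\otimes\dots\otimes f_m\in S^{\otimes m}$ defines an equivariant class on $\mathcal B^m$, hence on $Z$. We denote its integral over the class just constructed by $\langle c_1,\dots,c_m;\phi\rangle$. This is linear in each argument. For $w\in W^m$ we put $\phi_w=\prod_iw_i(f_i)\in S$, and extend this notation linearly in $\phi$.

**Proposition 2.5.** *For $w\in W^m$ and $\phi\in S^{\otimes m}$ we have*
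$$\langle\sigma_{1,w_1},\dots,\sigma_{m,w_m};\phi\rangle=\int_{Y_{\eta_w}}\phi_w.$$

Let $\Sigma$ be the fibre product of the $\Sigma_{i,w_i}$ over $\mathbf C$. It is flat over $\mathbf C$. Since $\sum h_i=0$, the sum map takes $\Sigma$ to $\mathfrak n$. The four operations in 2.4, applied to $[\Sigma]$, give a class on $[\mathcal N^{st}/G]$. Each operation commutes with passage to a fibre over $\mathbf C$. By properness, the integral of $\phi$ is the same on the fibres at $s=0$ and $s=1$. At $s=0$ it is the left hand side.

At $s=1$ we have $\Sigma_1\cong\prod(h_i+\mathfrak n)$, and the sum map is smooth. The group $U$ acts freely on its zero fibre, with slice $\{x_1=h_1\}\cong\mathfrak n^{m-2}$. The induced variety is thus $G\times^T\mathfrak n^{m-2}$. Its map to $Z$ is a closed embedding, because the regular semisimple element $x_1$ determines the inducing Borel subgroup.

The origin of $\mathfrak n^{m-2}$ maps to $(w_iB)_i\in\mathcal B^m$. So $\phi$ pulls back to $\phi_w$, and the linearization pulls back to the character of $T$ whose stable locus is $(\mathfrak n^{m-2})_{\eta_w}$. We obtain the right hand side.

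## 3. Examples

**3.1.** Assume that all $O_i$ are semisimple. For $e=0$, the space $E'$ in 1.1 is spanned by the product of the positive roots of $L$. Theorem 1.5 becomes:

(a) *We have $0\in O_1+\dots+O_m$ if and only if there exist $a_i\in O_i\cap\mathfrak t$ and $H$ as in 1.4, with root system $\Psi$, such that*
$$\sum_ia_i\in\mathbf C\Psi,\qquad\prod_{\alpha\in\Psi\cap R^+}\alpha^{z(\alpha)}\notin J_H,$$
*where $z(\alpha)$ is the number of $i$ with $\alpha(a_i)=0$.*

The second condition holds, for instance, when $z(\alpha)\le m-2$ for all $\alpha\in\Psi$ and the roots with $z(\alpha)<m-2$ span $\mathbf C\Psi$. In that case the product is the class of a nonempty toric subvariety of some $Y_\eta$.

**3.2.** Assume that $G$ is semisimple of rank $2$ and that $m=3$. The $N$ generators of $J_G$ form a basis of $S^{N-1}$. Hence a triple is admissible for $G$ if and only if $\sum b_{x_i}\le N-2$. Equivalently, the dimensions of its three orbits add up to at least $2\dim G$.

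**3.3.** In higher rank the degrees do not decide admissibility. Let $G=SL_4$ and $m=4$. Let $x_1,x_2,x_3$ be semisimple with multiplicities $(3,1)$, and let $x_4$ be regular. The orbit dimensions add up to $30=2\dim G$.

Write $y_{jk}$ for the roots and $\Delta$ for the product of the positive roots. Up to signs and the action of $W$, the space $E_{x_1}E_{x_2}E_{x_3}E_{x_4}/\Delta^2$ is spanned by
$$\frac1{y_{12}y_{13}y_{23}},\qquad\frac{y_{34}}{y_{12}^2y_{13}y_{14}},\qquad\frac{y_{23}y_{24}y_{34}}{(y_{12}y_{13}y_{14})^2}.$$
Expand the numerators in $y_{12},y_{13},y_{14}$. Each resulting term has poles only along the roots of a proper Levi subgroup, and these poles have order at most $2$. Hence the tuple is not admissible for $G$.

## 4. Proof of Theorem 1.5

**4.1.** We prove that (ii) implies (i). We replace $G$ by $H$ and $O_i$ by the $H$-orbit of $x_i$. By 1.3(a) we can discard the central components. So we may assume that $G$ is semisimple and that $p_1\cdots p_m\notin J_G$, with $p_i\in E_{x_i}$.

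By 2.2 there exist $\eta,\psi$ with $\int_{Y_\eta}p_1\cdots p_m\psi\ne0$. Write $-\eta$ as a sum of $m$ regular rational vectors and perturb them. This gives a generic $\theta$ and $w\in W^m$ with $Y_{\eta_w}=Y_\eta$.

By 2.5, the class $\otimes_iw_i^{-1}(p_i)$ is nonzero in $H^*_G(Z_0^{st})$. This class lies in $\otimes_iE_{x_i}$. By 1.2(a), we can find closed $B$-stable subvarieties $V_i\subset\bar O_i\cap(a_i+\mathfrak n)$, with $a_i\in\mathfrak t$, such that $\phi=\otimes_i[V_i]$ is nonzero in $H_G^*(Z_0^{st})$. Put $a=(a_i)$. We show:

(a) *$\phi$ is nonzero in $H^*_G(Z_a)$.*

The map $\tilde{\mathfrak g}^m\to\mathfrak t^m$ is smooth, and its fibres are symplectic with moment map $\sum x_i$. A moment map is submersive wherever the stabilizer is finite. Hence $Z^{st}\to\mathfrak t^m$ is smooth.

Let $G_c$ be a maximal compact subgroup of $G$. There is a compact $G_c$-stable subset of $Z_0^{st}$ on which $\phi$ is nonzero in $G_c$-equivariant cohomology. Lift the constant vector field $a$ on $\mathfrak t^m$ to a $G_c$-invariant vector field on $Z^{st}$. Its flow moves this subset equivariantly into $Z^{st}_{\epsilon a}$ for small $\epsilon>0$. So $\phi$ is nonzero on $Z_{\epsilon a}$. Scaling the $x_i$ identifies $Z_{\epsilon a}$ with $Z_a$ over $\mathcal B^m$, and (a) follows.

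On $\prod_iG\times^B(a_i+\mathfrak n)$, the element $\phi$ is the class of the closed subvariety $\prod_iG\times^BV_i$. By (a), this subvariety meets $Z_a$. A point of intersection gives a solution in $\prod\bar O_i$.

**4.2.** We now assume (i). Consider the connected reductive subgroups of maximal rank whose Lie algebra contains a solution in $\prod\bar O_i$. Let $H$ be one of minimal dimension; after conjugation we have $H\supset T$. Among the solutions in $\prod(\bar O_i\cap\mathfrak h)$, choose $(x_i)$ for which the sum of the dimensions of the $H$-orbits is minimal.

Condition 1.3(a) holds for $H$, and it remains to prove 1.3(b) for $H$. We replace $G$ by the adjoint group of $H$, and $O_i$ by the orbit of the image of $x_i$. If this group is trivial there is nothing to prove. So, for the rest of this section, we assume:

(a) *$G\ne1$ is adjoint, and $(x_i)\in\prod O_i$ is a solution;*

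(b) *every solution in $\prod\bar O_i$ lies in $\prod O_i$;*

(c) *no solution in $\prod\bar O_i$ lies in a proper reductive subalgebra of maximal rank.*

By (c), the solution $(x_i)$ is irreducible. Indeed, a solution in a parabolic subalgebra degenerates to a solution in a Levi subalgebra.

**4.3.** Let $a_i+e_i$, with $a_i\in\mathfrak t$, be the Jordan decomposition of an element of $O_i$. Let $L_i=Z_G(a_i)$, let $O_i'$ be the $L_i$-orbit of $e_i$, and let $b_i=b_{x_i}$.

Consider the finitely many complex numbers
$$\alpha(a_i)\qquad\text{and}\qquad\sum_i(\nu,w_ia_i),$$
where $\alpha\in R$, $(w_i)\in W^m$, and $\nu$ is $W$-conjugate to a fundamental coweight. Choose a $\mathbf Q$-linear map $\mathbf C\to\mathbf Q$ which kills none of the nonzero numbers in this list. It induces a map $\mathfrak t\to\mathfrak t_{\mathbf Q}$; let $\theta_i^0$ be the image of $a_i$.

After conjugation we may assume that each $\theta_i^0$ is dominant. It then defines an ample class on $G/P_i$, where $P_i\supset B$ has Levi subgroup $L_i$. Let $\mathfrak u_i$ be the nilradical of the Lie algebra of $P_i$. Until 4.7, stability and weights refer to $\theta^0$.

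For $s\in\mathbf C$ let
$$X_i(s)=G\times^{P_i}(sa_i+\bar O'_i+\mathfrak u_i)\subset\mathfrak g\times G/P_i.$$
These varieties form a closed family over $\mathbf C$. Replacing $\bar O_i'$ by an $L_i$-orbit $O_i''\subset\bar O_i'$, we obtain a *piece* of this family. Each piece is smooth over $\mathbf C$. Its fibres are symplectic with moment map $(x,y)\mapsto x$, being obtained by Hamiltonian induction from $sa_i+O_i''$. For $s\ne0$, the element $x/s$ is conjugate to an element of $a_i+O''_i$, so it lies in $\bar O_i$.

Let $X_i^\circ\subset X_i(0)$ be the open piece, defined by $O_i''=O_i'$. It has dimension $2(N-b_i)$. Let $\mathcal Z$ be the set of semistable points of $\prod X_i(0)$ with $\sum x_i=0$.

**Lemma 4.4.** *Every $z\in\mathcal Z$ is stable, has trivial stabilizer, and lies in $\prod X_i^\circ$.*

Every orbit closure in $\mathcal Z$ contains a closed orbit, and an orbit with finite stabilizer is not in the boundary of another orbit. So we may assume that the orbit of $z$ is closed in $\mathcal Z$. Its stabilizer $K$ is then reductive.

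If $K$ is infinite, let $D$ be a maximal torus of $K^0$. If $K$ is finite, let $D$ be any cyclic subgroup of $K$. The group $H=Z_G(D)^0$ is reductive of maximal rank, and we may assume that it contains $T$.

The Lie algebra components of $z$ lie in $\mathfrak h$. Each parabolic subgroup occurring in $z$ contains $D$, hence contains a maximal torus of $H$. So the centre of $H$ fixes $z$. By the choice of $D$, the Lie algebra of $K\cap H$ is therefore exactly the centre $\mathfrak z$ of $\mathfrak h$.

Let $F$ be the connected component through $z$ of the fixed locus of $D$ in the fibre product of the pieces containing $z$. It is smooth over $\mathbf C$, with symplectic fibres, and $\mu=\sum x_i$ is a moment map for $H$. On $F$, the $i$-th flag stays in a single orbit $Hw_iP_i/P_i$ with $w_i\in W$. Hence
$$(\nu,\mu)=s\sum_i(\nu,w_ia_i)\qquad(\nu\in\mathfrak z).$$

If $\mathfrak z\ne0$, then $H$ is a Levi subgroup, and $\mathfrak z$ is spanned by elements $\nu$ as in 4.3. Semistability of $z$, tested on $\pm\nu$, gives $\sum(\nu,w_i\theta^0_i)=0$. By the choice of $\theta^0$, this gives $\sum(\nu,w_ia_i)=0$. In all cases, therefore, $\mu$ maps $F$ to $[\mathfrak h,\mathfrak h]$.

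Along the fibre at $z$, the differential of $\mu$ has image $\mathfrak z^\perp\cap\mathfrak h=[\mathfrak h,\mathfrak h]$. Hence $\mu$ has zeros on $F$ with $s\ne0$. Dividing by $s$, we get a solution in $\mathfrak h$ whose $i$-th entry is conjugate to an element of $a_i+O_i''$. By 4.2(b), $O_i''=O_i'$. By 4.2(c), $H=G$, so $D=1$. This holds for every permitted $D$, so $K=1$. The lemma follows.

**Lemma 4.5.** *Consider the pairs $(z,\lambda)$, where $z=(x_i,y_i)_i\in\mathcal Z$ and $\lambda$ is a rational cocharacter with $x_i\in\mathfrak g_{\ge1}(\lambda)$ for all $i$.*

(a) *Such pairs exist, and $\mathrm{wt}(z,\lambda)$ attains a minimum on them.*

(b) *If $(z,\lambda)$ attains the minimum, then*
$$z_0=\lim_{t\to0}\big(t^{-1}\mathrm{Ad}(\lambda(t))x_i,\ \lambda(t)y_i\big)_i$$
*lies in $\mathcal Z$, and $\lambda$ is an integral cocharacter.*

In the limit, $t$ is replaced by a suitable power if $\lambda$ has denominators.

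Consider the locus $\sum x_i=0$ in the whole family $\bigcup_s\prod_iX_i(s)$. The irreducible solution in 4.2 gives a stable point of it with $s=1$. By 2.3(a), the image of its semistable locus in $\mathbf C\times\mathfrak g^m/\!/G$ is closed. This image is nonempty and stable under scaling, so it contains the origin. Thus some $z\in\mathcal Z$ has $(x_i)$ in the null cone of $\mathfrak g^m$. The Hilbert–Mumford theorem gives $\lambda$ with $x_i\in\mathfrak g_{\ge1}(\lambda)$ for all $i$.

Any pair is conjugate to one with $\lambda$ dominant. The weight is then a linear function of $\lambda$, determined by the Schubert cells containing the $y_i$. The constraints are $\alpha(\lambda)\ge1$ for the roots $\alpha$ occurring in the $x_i$. So there are finitely many rational linear programs to consider, and each is bounded below by $0$. This proves (a).

Suppose that $z_0$ is unstable. By Kempf's theorem [Ke78], its optimal destabilizing cocharacters all define the same parabolic subgroup $Q$, and each maximal torus of $Q$ contains one of them. (We apply the theorem to the product of $\mathfrak g^m$ with an affine cone over $\prod G/P_i$, and to the closed subset $\mathfrak g^m\times\{0\}$.) Scaling the $x_i$ does not change $Q$, and $\lambda$ fixes $z_0$ up to such a scaling. So $\lambda$ takes values in $Q$.

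Hence there is a cocharacter $\nu$ commuting with $\lambda$ such that the Lie algebra components of $z_0$ lie in $\mathfrak g_{\ge0}(\nu)$ and $\mathrm{wt}(z_0,\nu)<0$. For small rational $\epsilon>0$ we then have $x_i\in\mathfrak g_{\ge1}(\lambda+\epsilon\nu)$ and
$$\mathrm{wt}(z,\lambda+\epsilon\nu)=\mathrm{wt}(z,\lambda)+\epsilon\,\mathrm{wt}(z_0,\nu).$$
This contradicts minimality. Thus $z_0\in\mathcal Z$.

Finally, $\exp(2\pi\sqrt{-1}\lambda)$ fixes $z_0$, so it equals $1$ by 4.4. This proves (b).

**4.6.** We fix a minimizing pair $(z,\lambda)$ with $\lambda$ dominant. Let $P=P(\lambda)$, with Lie algebra $\mathfrak p$. As $\lambda$ is integral, $\mathfrak u=\mathfrak g_{\ge1}(\lambda)$ is the nilradical of $\mathfrak p$. Let $\rho$ be the action
$$\rho(t)(x,y)=(t^{-1}\mathrm{Ad}(\lambda(t))x,\lambda(t)y)$$
of $\mathbf C^*$ on $X_i(0)$. Let $\Omega_i\subset G/P_i$ be the $P$-orbit of the $i$-th flag of $z$.

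On $\{(x,y)\in X_i(0);\ x\in\mathfrak u,\ y\in\Omega_i\}$, the limit under $\rho$ as $t\to0$ exists and is a morphism. Let $A_i$ be the open subset where the limit lies in $X_i^\circ$. It is a $P$-stable locally closed subset of $X^\circ_i$, and is a disjoint union of attracting sets of components of the fixed locus.

By [BB73], $A_i$ is smooth, and its tangent space at a fixed point is the sum of the weight spaces of weight $\ge0$. The symplectic form pairs the weights $k$ and $-1-k$, and these are integers. Hence

(a) *$A_i$ has pure dimension $N-b_i$.*

Let $\bar A_i$ be the closure of $A_i$ in $X_i(0)$, and let $A=\mathcal Z\cap\prod\bar A_i$. It contains $z$. We show:

(b) *$A\subset\prod A_i$, and the sum map $\prod A_i\to\mathfrak u$ is smooth at every point of $A$;*

(c) *the map $G\times^PA\to\mathcal Z$ is finite.*

Let $z'\in A$. By 2.3(b) we have $\mathrm{wt}(z',\lambda)\le\mathrm{wt}(z,\lambda)$, and minimality forces equality. So the flags of $z'$ lie in the $\Omega_i$, and $(z',\lambda)$ is a minimizing pair. By 4.5 and 4.4, its limit $z'_0$ lies in $\mathcal Z\subset\prod X_i^\circ$. Hence $z'\in\prod A_i$.

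Let $\mathcal T$ be the tangent space of $\prod X_i^\circ$ at $z_0'$. The stabilizer of $z_0'$ is trivial. So the differential $\mathcal T\to\mathfrak g$ of the moment map is surjective, and the infinitesimal action $\mathfrak g\to\mathcal T$ is injective. The first map takes the weight space $\mathcal T_k$ to $\mathfrak g_{k+1}(\lambda)$, and the second takes $\mathfrak g_k(\lambda)$ to $\mathcal T_k$. Therefore
$$\mathcal T_{\ge0}\to\mathfrak u\ \text{ is surjective},\qquad\mathfrak g/\mathfrak p\to\mathcal T/\mathcal T_{\ge0}\ \text{ is injective}.$$
Thus the sum map is smooth at $z_0'$, and the map in (c) is unramified at $(1,z_0')$. These conditions are open and $\rho$-invariant, so they also hold at $z'$. The map in (c) is proper, since $A$ is closed in $\mathcal Z$. This proves (b) and (c).

By (a) and (b), the quotient $[A/P]$ is nonempty of pure dimension
$$d_0=\sum_i(N-b_i)-\dim\mathfrak u-\dim P=d-\sum_ib_i.$$
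By (c), it is finite over the fibre of $\mathcal Z/G\to\mathfrak g^m/\!/G$ at the origin. This fibre is projective, and $\theta^0$ defines an ample class on it. Let $\omega\in S^{\otimes m}$ be the corresponding element of degree one. Then

(d) $\int_{[A/P]}\omega^{d_0}\ne0$.

**4.7.** We now pass to full flags. Let $q_i:G\times^B\mathfrak n\to\mathfrak g\times G/P_i$ be the obvious map, and let $q=\prod q_i$. Over $X_i^\circ$, the reduced inverse image under $q_i$ is a fibre bundle with fibre $\mathcal B^{L_i}_{e_i}$.

Let $c_i$ be the closure of $q_i^{-1}(A_i)$. It is $P$-stable and contained in $\Lambda$. By 4.6(a) it has pure dimension $N$. So it defines an element of $\mathcal C$.

Choose a generic $\theta$ as in 2.3, sufficiently close to $\theta^0$. By 2.3(a), a point of $Z_0$ is $\theta$-stable if its image under $q$ is $\theta^0$-stable, and is $\theta$-unstable if its image is $\theta^0$-unstable. With 4.4, this gives
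$$Z_0^{st}\cap\prod_ic_i=\tilde A,\qquad\text{where }\tilde A=q^{-1}(A).$$

We compute the class attached to $c_1,\dots,c_m$ in 2.4. On $\prod c_i$ the sum map takes values in $\mathfrak u\subset\mathfrak n$. By 4.6(b) and the excess intersection formula, the first operation gives, on the stable locus,
$$e(\mathfrak n/\mathfrak u)\cap[\tilde A],$$
where $e$ denotes the equivariant Euler class. The variety $\tilde A$ is $P$-stable. On the fibres $P/B$ of $G\times^B\tilde A\to G\times^P\tilde A$, the $B$-module $\mathfrak n/\mathfrak u$ gives the cotangent bundle. Its Euler class has degree $\pm\chi(P/B)\ne0$. Therefore
$$\langle c_1,\dots,c_m;\phi\rangle=\pm\chi(P/B)\int_{[\tilde A/P]}\phi\qquad(\phi\in S^{\otimes m}).$$

By 1.1(c), choose $p_i\in E_{x_i}$ with nonzero integral over $\mathcal B^{L_i}_{e_i}$. Take $\phi=(p_1\otimes\dots\otimes p_m)\,\omega^{d_0}$. Integrating along the fibres of $\tilde A\to A$ and using 4.6(d), we find
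$$\langle c_1,\dots,c_m;\phi\rangle=\pm\chi(P/B)\prod_i\Big(\int_{\mathcal B^{L_i}_{e_i}}p_i\Big)\int_{[A/P]}\omega^{d_0}\ne0.$$

Expand each $c_i$ in the basis 2.4(a). By 2.5, there exists $w\in W^m$ with $\int_{Y_{\eta_w}}\phi_w\ne0$. By 2.2 we have $\phi_w\notin J_G$. But $\phi_w$ is a multiple of $\prod_iw_i(p_i)$, and $w_i(p_i)\in E_{x_i}$. Hence 1.3(b) holds. This completes the proof of Theorem 1.5.

## 5. Further results

**5.1.** Let $a_i\in\mathfrak t$ be the semisimple part of an element of $O_i$. The tuple $(O_i)$ is *generic* if $\sum a_i\in[\mathfrak g,\mathfrak g]$, and if $\sum w_ia_i\notin[\mathfrak m,\mathfrak m]$ for all $(w_i)\in W^m$ and all proper Levi subalgebras $\mathfrak m\supset\mathfrak t$. We show:

(a) *If $(O_i)$ is generic and $\prod\bar O_i$ contains a solution $(x_i)$, then $(x_i)$ is irreducible and $\prod O_i$ contains a solution.*

A solution in a proper parabolic subalgebra would degenerate to one in a Levi subalgebra. Its central components there would contradict genericity. So $(x_i)$ is irreducible.

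The centralizer of a nonzero element of $[\mathfrak g,\mathfrak g]$ lies in a proper parabolic subalgebra. Hence no such element commutes with all the $x_i$, and $\sum[\mathfrak g,x_i]=[\mathfrak g,\mathfrak g]$. This means that

(b) *the map $G^m\to[\mathfrak g,\mathfrak g]$, $(g_i)\mapsto\sum\mathrm{Ad}(g_i)x_i$, is submersive at $1$.*

By the implicit function theorem, this map still has a zero when the $x_i$ are replaced by nearby points of $O_i$. This proves (a). Combining (a) with Theorem 1.5 we obtain:

**Corollary 5.2.** *Let $(O_1,\dots,O_m)$ be generic. Then $O_1\times\dots\times O_m$ contains an irreducible solution if and only if condition* 1.5(ii) *holds.*

In this case any $H$ occurring in 1.5(ii) has the same connected centre as $G$, by 1.3(a).

**5.3.** Let $(O_i)$ be generic and satisfy 1.5(ii), and let $(x_i)\in\prod O_i$ be a solution. The map
$$(\epsilon,(g_i))\mapsto\epsilon^{-1}\log\prod_i\exp(\epsilon\,\mathrm{Ad}(g_i)x_i)$$
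is holomorphic near $(0,1)$ and takes values in $[\mathfrak g,\mathfrak g]$. At $\epsilon=0$ it is the map in 5.1(b). Hence, for all small $\epsilon$, the product of the conjugacy classes $\exp(\epsilon O_i)$ contains $1$.

**5.4.** Subgroups $H$ which are not Levi subgroups enter the proof only to remove the finite stabilizers in 4.4, and so to make $\lambda$ integral in 4.5. There are no such subgroups in type $A$. We do not know whether they can be omitted from Theorem 1.5 in general.

The space $E_g$ of [L15], [L20] is defined for every element $g$ of the group. So condition 1.3(b) also makes sense for conjugacy classes in $G$. It would be interesting to know whether it governs the multiplicative problem beyond 5.3.
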